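\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Small noise prevents infinite stretching of the vorticity in the 3D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The 3D incompressible Euler equations are considered, with the vorticity transported and stretched by an additional, prescribed fluctuation of the velocity. We prove that small fluctuations, smooth in space, can prevent blow-up for all times and for a whole set of large initial data at once. For a compact set of smooth data in $\R^3$, which may contain data that blow up, this is done by a high frequency field whose flow moves no point by more than $\eps$. For a ball of analytic data on the torus it is done, with probability $1-\eps$, by a space-homogeneous Stratonovich white noise of total variance $\eps$. In both cases the solutions follow the unperturbed ones while these remain regular.
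\end{abstract}

\section{Introduction}

Consider, on $\R^3$ or on $\T^3=(\R/2\pi\Z)^3$, the Euler equations in vorticity form with a fluctuating advecting velocity:
\begin{equation}
d\omega+[u+\xi_0,\omega]\,dt+\sum_{j=1}^2[\xi_j,\omega]\circ dW^j=0,\qquad \omega=\curl u,\quad \dv u=0. \label{euler}
\end{equation}
Here $[a,b]=(a\cdot\nabla)b-(b\cdot\nabla)a$, the $\xi_j(t,x)$ are given deterministic divergence-free fields, and $W^1,W^2$ are independent Brownian motions. On the torus $u$ has mean zero. The fluctuation both transports and stretches $\omega$, so vortex lines remain frozen into the total motion. This is the Lie transport noise of \cite{Holm}, \cite{CFH}.

Flandoli, Maurelli and Neklyudov \cite{FMN} studied the passive version of (\ref{euler}), where $u$ is a given H\"older field, and proved that an arbitrarily small noise prevents infinite stretching. They asked whether noise can do the same for the vorticity of the 3D Euler equations. For the passive model they also asked whether white noise can be replaced by small high frequency fluctuations of another kind. Their noise is constant in space, and in (\ref{euler}) a translation removes it. It is now known that there are singularities to be prevented: smooth solutions of the unperturbed equations can blow up, see \cite{OpenAI}, \cite{ABC} and, for $H^\infty$ data in $\R^3$, \cite{SWZ}.

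We show that both kinds of fluctuation can prevent blow-up in the nonlinear, inviscid problem. Let $u^E$ be the unperturbed solution with the same initial velocity $u_0$, and put
\[
\tau_\eps=\inf\{t\ge0:\ \max(t,\|u^E(t)\|_{H^3})\ge1/\eps\}.
\]
The function spaces are defined at the end of this section.

\begin{theorem}
\label{main}Let $\eps\in(0,1)$.

i) On $\R^3$, let $\xi_1=\xi_2=0$ and let $\mathcal K$ be a compact subset of $H^\infty_\sigma$. There is a smooth field $\xi_0$, bounded with all its derivatives on bounded time intervals, whose flow satisfies
\[
|\Phi_t(x)-x|\le\eps\qquad\text{for all }t\ge0,\ x\in\R^3,
\]
such that for every $u_0\in\mathcal K$ the solution of (\ref{euler}) is smooth for all $t\ge0$. Moreover $\int_0^{\tau_\eps}\|u-u^E\|_{L^2}^2\,dt\le\eps$.

ii) On $\T^3$, let $\xi_0=0$, $\beta\in(0,\frac12)$, $\rho>0$, and let $\mathcal K\subset L^2_\sigma$ be bounded in the analytic class $H^4_\rho$. There are smooth fields $\xi_1,\xi_2$, with space-homogeneous covariance and
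\[
\sum_{j=1}^2\int_0^\infty\|\xi_j(t)\|_{C^\beta}^2\,dt\le\eps,
\]
such that, with probability at least $1-\eps$, the solutions of (\ref{euler}) from all $u_0\in\mathcal K$ are smooth for all $t\ge0$. The noise vanishes outside a set of times $I$ of measure at most $\eps$. On the same event, for $t\notin I$,
\[
\big|\,\|u(t)\|_{L^2}-\|u_0\|_{L^2}\big|\le\eps,\qquad\text{and}\qquad\|u(t)-u^E(t)\|_{L^2}\le\eps\ \text{ if }t\le\tau_\eps.
\]
\end{theorem}

The limits of the result should be kept in mind. The fluctuations depend on time and are designed for the set $\mathcal K$, although they do not depend on the datum in $\mathcal K$ or on the solution. They are small in their cumulated effect, not in their instantaneous intensity. Part (i) applies to the known singular data in $H^\infty(\R^3)$. Part (ii) needs analytic data, and the blow-up theorems quoted above do not provide analytic examples. We do not prove (ii) for general smooth data, for time-independent fields, or with probability one.

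Earlier results on the prevention of blow-up in three dimensions rely on some form of damping. For the Euler equations it comes from a noise proportional to the solution, either large \cite{GV} or superlinear \cite{BMX}, \cite{Bag}, or, on finite time intervals, from a large nonlocal pseudo-transport noise \cite{JR}. For the Navier--Stokes equations it comes from the eddy viscosity \cite{Gal} of a large transport noise without stretching, acting on the vorticity \cite{FL} or on the velocity \cite{Agr}. The closest result with the noise of (\ref{euler}) is \cite{ABL}, which treats the Navier--Stokes equations with logarithmic hyperdissipation. In Theorem \ref{main} there is no viscosity, and the effective dynamics is conservative. It is a vortex blob equation in (i) and the Galerkin truncation of the Euler equations in (ii).

Several ideas come from elsewhere. That averaging over small Lagrangian displacements should regularize the Euler equations is the heuristic behind the Euler-$\alpha$ model \cite{HMR}; see \cite{MM} for the regularized equations. Volume-preserving deformations are used to modify a field at small scales, for another purpose, in \cite{EPP}. The starting point of (ii) is the $\alpha$-effect of dynamo theory \cite{Mof}, derived rigorously for a passive resistive field in \cite{BL}. We enlarge it by saturation, as in geometric control theory \cite{AS}, \cite{GHM}; in \cite{GHM} blow-up is avoided by an additive control. Our averaging over sign changes is a form of dynamical decoupling \cite{VKL}. The stability result of Section \ref{seclayer} combines the transported phases of nonlinear geometric optics \cite{Che} with the analytic treatment of thin vortex layers, known in two dimensions \cite{BP}, \cite{EFM}.

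\subsection{Notations}

We write $L^2_\sigma$, $H^j_\sigma$ and $H^\infty_\sigma=\bigcap_jH^j_\sigma$ for spaces of divergence-free fields, with mean zero on $\T^3$. The orthogonal projection on $L^2_\sigma$ is $P$, and $f\equiv g$ means $Pf=Pg$, that is, $\curl f=\curl g$. Norms and scalar products without subscript are those of $L^2$. We set $\la k\ra=(1+|k|^2)^{1/2}$, and $a(D)$ is the Fourier multiplier with symbol $a(k)$. Expectation is denoted by $\mathbf E$. On $\T^3$ and $\T^4$, the space $H^s_\rho$ has the norm
\[
\|f\|_{s,\rho}^2=\sum_k\la k\ra^{2s}e^{2\rho|k|}|\hat f(k)|^2 .
\]

All diffeomorphisms $\Psi$ preserve volume, and $\Psi-\id$ is bounded with all its derivatives (periodic, on the torus). We set
\[
\Psi^*f=(D\Psi)^Tf\circ\Psi,\qquad\Psi_*f=(D\Psi\,f)\circ\Psi^{-1},\qquad Q_\Psi=P\Psi^*,\qquad M_\Psi=\Psi_*P\Psi^*.
\]
The operators $\Psi^*$ and $\Psi_*$ are adjoint, and $\curl\Psi^*f=(\Psi^{-1})_*\curl f$. Hence $Q_{\Psi\circ\Psi'}=Q_{\Psi'}Q_\Psi$, and $M_\Psi=Q_\Psi^*Q_\Psi$ on $L^2_\sigma$.

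If $F$ depends on an angle $\theta$, then $\bar F$ is its mean in $\theta$, $\tilde F=F-\bar F$, and $\partial_\theta^{-1}\tilde F$ is the primitive of $\tilde F$ with mean zero.

\section{The deterministic case: high frequency fluctuations}

\subsection{The Lagrangian picture}

This subsection serves both parts of the theorem. Let $\Phi_t$ be the flow of $\xi_0\,dt+\sum_j\xi_j\circ dW^j$; it will always be an explicit composition of shears. Put $\Psi_t=\Phi_t^{-1}$ and $u=Q_{\Psi_t}v$, which means
\[
\omega(t,\Phi_t(x))=D\Phi_t(x)\curl v(t,x).
\]
By the chain rule, or by the It\^o--Kunita--Wentzell formula as in \cite[Section 3.1]{FMN}, equation (\ref{euler}) becomes
\begin{equation}
\partial_tv+B_t(v,v)=0,\qquad B_t(f,g)=P(\curl f\times M_tg), \label{lag}
\end{equation}
with $M_t=M_{\Psi_t}$. Thus the fluctuation only changes the Biot--Savart law. A smooth solution of (\ref{euler}) is one for which $v$ is $C^1$ in time with values in $H^\infty_\sigma$ and solves (\ref{lag}), path by path.

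Let $M_t$ be any family of operators that is strongly continuous on every $H^j_\sigma$. Since $\curl f\times U\equiv(U\cdot\nabla)f+(DU)^Tf$, the usual product estimates give
\begin{equation}
\|B_t(f,g)\|_{H^3}\le C_0\|f\|_{H^4}\|g\|_{H^3},\qquad|\la B_t(f,g),f\ra_{H^3}|\le C_0\|f\|_{H^3}^2\|g\|_{H^3}, \label{kato}
\end{equation}
with $C_0$ proportional to the norm of $M_t$ on $H^3$. For solutions they give
\begin{equation}
\frac d{dt}\|v\|_{H^j}\le C_j\big(\|DM_tv\|_{L^\infty}\|v\|_{H^j}+\|\curl v\|_{L^\infty}\|M_tv\|_{H^j}\big). \label{high}
\end{equation}
So the classical energy method \cite{Kato} applies to (\ref{lag}). There is a unique maximal smooth solution, and it continues as long as its $H^3$ norm is bounded. Its lifespan is lower semicontinuous, and the solution is continuous, as a function of the datum and of the noise path. In particular solutions are adapted, and the events considered in Section 3 are measurable.

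\begin{lemma}
\label{defect}Let $B_t$ be bilinear maps, piecewise strongly continuous in $t$, which satisfy (\ref{kato}). Let $V\in C([0,\tau];H^\infty_\sigma)$, with $\tau\le T$ and $\|V\|_{H^4}\le R$. Define its defect by
\[
d(t)=V(t)-V(0)+\int_0^tB_s(V,V)\,ds,\qquad d_*=\sup_{t\le\tau}\|d(t)\|_{H^4}.
\]
There is $C=C(C_0,R,T)$ such that, if $d_*\le1/C$, a smooth solution of $\partial_tv+B_t(v,v)=0$ with $v(0)=V(0)$ satisfies $\|v-V\|_{H^3}\le Cd_*$ on $[0,\tau]$, as long as it exists.
\end{lemma}

\begin{proof}
Put $Z=V-d$ and $w=v-Z$. Then $w(0)=0$ and
\[
-\partial_tw=B_t(w,v)+B_t(Z,w)+B_t(Z,Z)-B_t(V,V).
\]
By (\ref{kato}), $\frac d{dt}\|w\|_{H^3}\le C(\|w\|_{H^3}+\|w\|_{H^3}^2+d_*)$. Gronwall's lemma concludes the proof.
\end{proof}

\subsection{Two shears which act as a mollifier}

In the rest of this section we work in $\R^3$. A diffeomorphism cannot destroy vorticity. It can, however, fold part of it so finely that this part induces almost no velocity. Let $J_0(r)=\frac1{2\pi}\int_0^{2\pi}e^{ir\sin\theta}d\theta$ be the Bessel function, and let $\mu(k)=\prod_{i=1}^3J_0(k_i)^6$. Since $|J_0(r)|\le C\la r\ra^{-1/2}$,
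\begin{equation}
|\mu(k)|\le\min(1,C\la k\ra^{-3}),\qquad|\mu(k)-1|\le C|k|. \label{mu}
\end{equation}

\begin{proposition}
\label{moll}There are constants $b,C$ with the following property. For every large integer $\lambda$ there is a composition $\Psi$ of $36$ smooth $2\pi$-periodic shears, each with displacement at most $1$, such that
\[
\|Q_\Psi f-\mu(D)f\|\le C\lambda^{-1}\|f\|_{H^2}\quad\text{for }f\in H^\infty_\sigma,\qquad1+\|Q_\Psi\|_{L^2\to L^2}^2\le\lambda^b.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1} (one shear). Let $S(x)=x+z(x)e$, with $e$ constant and $e\cdot\nabla z=0$. Then
\begin{equation}
S^*f\equiv f+\int_0^{z(x)}(\curl f\times e)(x+se)\,ds. \label{homot}
\end{equation}
Indeed $\curl f\times e=(e\cdot\nabla)f-\nabla(f\cdot e)$, so the two sides differ by the gradient of $\int_0^{z(x)}(f\cdot e)(x+se)\,ds$.

\textbf{Step 2} (two shears). Let $h$ be smooth and $2\pi$-periodic, with $0\le h\le2\pi$, $|h'|\le C\lambda$, and $h(\phi)=\phi$ on $[\lambda^{-1},2\pi-\lambda^{-1}]$. Set
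\[
S_1(x)=x+\sin(\lambda x_3)e_1,\qquad S_2(x)=x+\lambda^{-1}h(\lambda^2x_2)e_3 .
\]
The norm of $Q_{S_1\circ S_2}$ on $L^2$ is at most $C\lambda^3$. Write $O(r)$ for a field with $L^2$ norm at most $Cr\|f\|_{H^2}$. We claim that
\begin{equation}
S_2^*S_1^*f\equiv J_0(D_1)f+O(\lambda^{-1}). \label{two}
\end{equation}
By (\ref{homot}), $S_1^*f\equiv F(x,\lambda x_3)$, where
\[
F(x,\theta)=f(x)+\int_0^{\sin\theta}(\curl f\times e_1)(x+se_1)\,ds .
\]
The one-dimensional Sobolev inequality gives $\sup_\theta(|F|+|\nabla_xF|+|\partial_\theta F|)=O(1)$. For fixed $\theta$, (\ref{homot}) gives $F(\cdot,\theta)\equiv f(\cdot+\sin\theta\,e_1)$, hence $\bar F\equiv J_0(D_1)f$. Since $\tilde F_1=0$, we have $S_1^*f\equiv f_1+f_2$, with
\[
f_1=\bar F+\tilde F_3(x,\lambda x_3)e_3,\qquad f_2=\tilde F_2(x,\lambda x_3)e_2 .
\]
No $\theta$-derivative appears in $\curl f_1$, so $\curl f_1=O(1)$. Thus (\ref{homot}) gives $S_2^*f_1\equiv f_1+O(\lambda^{-1})$. Subtracting the gradient of $\lambda^{-1}(\partial_\theta^{-1}\tilde F_3)(x,\lambda x_3)$, we get $f_1\equiv\bar F+O(\lambda^{-1})$.

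Since $(DS_2)^Te_2=e_2$ and $|S_2(x)-x|\le2\pi/\lambda$,
\[
S_2^*f_2=g(x,\lambda x_3,\lambda^2x_2)e_2+O(\lambda^{-1}),\qquad g(x,\theta,\phi)=\tilde F_2(x,\theta+h(\phi)).
\]
By the choice of $h$, the mean of $g$ in $\phi$ is at most $C\lambda^{-1}\sup_\theta|F|$ in absolute value. Let $G$ be the primitive in $\phi$, vanishing at $\phi=0$, of $g$ minus this mean. Subtracting the gradient of $\lambda^{-2}G(x,\lambda x_3,\lambda^2x_2)$ leaves only the mean and the terms $\lambda^{-1}\partial_\theta G\,e_3$ and $\lambda^{-2}\nabla_xG$. So $S_2^*f_2\equiv O(\lambda^{-1})$, and (\ref{two}) follows.

\textbf{Step 3} (composition). For $j=1,\dots,18$ let $Q_j$ be the operator of Step 2 with parameter $\lambda_j=\lambda^{4^{18-j}}$. Permute the coordinates so that each $J_0(D_i)$ occurs six times among the limits $\mu_j$. Then
\[
Q_{18}\cdots Q_1-\mu(D)=\sum_jQ_{18}\cdots Q_{j+1}(Q_j-\mu_j)\mu_{j-1}\cdots\mu_1 .
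\]
Since $\prod_{i>j}\lambda_i^3=\lambda_j/\lambda$, each term has norm at most $C/\lambda$ from $H^2$ to $L^2$. The second bound holds with $b=2\cdot4^{18}$.
\end{proof}

\subsection{The averaged equation}

Proposition \ref{moll} says nothing useful at frequencies above $\lambda^{1/2}$, where $M_\Psi$ may be very large. We average so that the operator is a scalar multiplier which varies slowly there.

Fix $\delta\in(0,1)$. For $y=(x_0,O,s)\in\T^3\times O(3)\times[-1,1]$, let $\Psi^y$ be the conjugate of $\Psi$ by the similarity $x\mapsto\delta e^sO(x+x_0)$. Then $|\Psi^y-\id|\le C\delta$ and
\begin{equation}
\|Q_{\Psi^y}f-\mu(\delta e^sO^TD)f\|\le C\lambda^{-1}\|f\|_{H^2}. \label{Qy}
\end{equation}
Let $\nu$ be the product of the Haar probabilities in $x_0$ and $O$ and of the probability density $\gamma(s)=c\lambda^{-b|s|}$; note that $c\le b\log\lambda$. Set
\[
M=\int M_{\Psi^y}\,d\nu(y),\qquad\text{so that}\qquad\la Mf,f\ra=\int\|Q_{\Psi^y}f\|^2\,d\nu(y).
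\]
The average in $(x_0,O)$ commutes with all isometries. The stabilizer of $k$ in $O(3)$ acts irreducibly on $k^\perp\otimes\mathbb C$, so this average is a scalar radial multiplier. By scaling its symbol is $m_1(\delta e^s|k|)$, with $0\le m_1\le\lambda^b-1$. Hence $M=m(D)$, where $m(k)=\int m_1(\delta e^s|k|)\gamma(s)\,ds$.

This is a convolution in $\log|k|$. The derivative of $\gamma$ is bounded by $b(\log\lambda)\gamma$, plus two point masses of size $c\lambda^{-b}$. Therefore
\begin{equation}
1+m\le\lambda^b,\qquad|k|\,|\nabla m|\le C(\log\lambda)(1+m). \label{m1}
\end{equation}
Using (\ref{mu}) and (\ref{Qy}), with $\hat f$ concentrated near $\pm k$, we also get
\begin{equation}
\sqrt m\le\min(1,C\la\delta k\ra^{-3})+C\lambda^{-1}\la k\ra^2,\qquad|\sqrt m-1|\le C\delta|k|+C\lambda^{-1}\la k\ra^2. \label{m2}
\end{equation}
Let $M^\flat$ have symbol $m^\flat=m\,1_{\{|k|\le\lambda^{1/5}\}}$. For $\lambda$ large, depending on $\delta$, (\ref{m2}) gives
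\begin{equation}
m^\flat\le\min(2,C_\delta\la k\ra^{-6}),\qquad|m^\flat-1|\le C\delta\la k\ra. \label{m3}
\end{equation}

\begin{proposition}
\label{aver}Fix $\delta$, $T$ and a bounded set $\mathcal K\subset H^\infty_\sigma$. For large $\lambda$, the solutions $v$ and $v^\flat$ of (\ref{lag}) with operators $M$ and $M^\flat$ and datum in $\mathcal K$ exist on $[0,T]$. Moreover $\sup_{t\le T}\|v-v^\flat\|_{H^3}\to0$ as $\lambda\to\infty$, uniformly on $\mathcal K$.
\end{proposition}

\begin{proof}
Constants may depend on $\delta,T,\mathcal K$, but not on $\lambda$.

\textbf{Step 1} (the vortex blob equation). The quantity $\la M^\flat v^\flat,v^\flat\ra$ is conserved. By (\ref{m3}) it controls $\|M^\flat v^\flat\|_{H^3}^2$, hence the Lipschitz norm of the field $M^\flat v^\flat$, which transports and stretches $\omega^\flat=\curl v^\flat$. So $\|\omega^\flat\|_{L^\infty}$ is bounded on $[0,T]$. By (\ref{high}), so is every Sobolev norm of $v^\flat$. By (\ref{m2}), so is every Sobolev norm of $Mv^\flat$. By (\ref{m1}), the field $r=\omega^\flat\times(M-M^\flat)v^\flat$ satisfies $\|r\|_{H^3}\le C_n\lambda^{-n}$ for every $n$.

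\textbf{Step 2} (the weight). Let $a=\sqrt{1+m}$. We have
\[
a(k)\le C\la k-l\ra^{2b}a(l).
\]
Indeed, if $|k-l|\ge\lambda^{1/4}$ this follows from $1\le a\le\lambda^{b/2}$. If $|k|\le\lambda^{1/2}$, then $a(k)\le C$ by (\ref{m2}). In the remaining case $|\nabla\log a|\le C\lambda^{-1/2}\log\lambda$ on the segment from $k$ to $l$. It follows that
\[
|l|\,|a(k)-a(l)|\le C(\log\lambda)\,|k-l|\min(\la k-l\ra^{2b},\lambda^b)\,a(l).
\]
This is immediate if $|l|\le2|k-l|$; otherwise use (\ref{m1}) on the segment.

Write $a$ also for $a(D)$. Young's inequality in Fourier variables now gives, for some fixed $j$ and for divergence-free $U$,
\begin{gather}
\|a(\varphi f)\|\le C\|\varphi\|_{H^j}\|af\|, \label{F1}\\
|\la a^2f,(U\cdot\nabla)f\ra|=|\la af,[a,U\cdot\nabla]f\ra|\le C(\log\lambda)\min(\|U\|_{H^j},\lambda^b\|U\|_{H^3})\|af\|^2. \label{F2}
\end{gather}

\textbf{Step 3} (energy estimate). The difference $w=v-v^\flat$ solves
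\[
\partial_tw+P\big(\curl w\times Mv^\flat+\omega^\flat\times Mw+\curl w\times Mw+r\big)=0.
\]
Put $\mathcal N^2=\sum_{|\alpha|\le3}\lambda^{-2b|\alpha|}\|a\partial^\alpha w\|^2$, so that $\|w\|_{H^3}\le C\lambda^{3b}\mathcal N$. Apply $\partial^\alpha$ and test with $\lambda^{-2b|\alpha|}a^2f$, where $f=\partial^\alpha w$.

Up to a gradient, the first term gives $(Mv^\flat\cdot\nabla)f$, plus derivatives of $w$ of order at most $|\alpha|$ with smooth coefficients. By (\ref{F1}) and (\ref{F2}) it contributes at most $C(\log\lambda)\mathcal N^2$.

In the second term the largest part cancels, because $\la Mf,\omega^\flat\times Mf\ra=0$. Hence
\[
|\la a^2f,\omega^\flat\times Mf\ra|=|\la f\times\omega^\flat,Mf\ra|\le\|a(f\times\omega^\flat)\|\,\|af\|\le C\|af\|^2 .
\]
When a derivative falls on $\omega^\flat$, we lose a factor $\sup a^2\le\lambda^b$ and gain $\lambda^{-b}$ from the weights in $\mathcal N$. So the second term contributes at most $C\mathcal N^2$.

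In the third term we use the second bound in (\ref{F2}) for $(Mw\cdot\nabla)f$. What remains has $L^2$ norm at most $C\|w\|_{H^3}\|Mw\|_{H^3}$, up to a gradient. So this term contributes at most $\lambda^C\mathcal N^3$. Altogether
\[
\dot{\mathcal N}\le C(\log\lambda)\mathcal N+\lambda^C\mathcal N^2+C_n\lambda^{-n},\qquad\mathcal N(0)=0,
\]
for every $n$, with $C$ independent of $n$. While $\lambda^C\mathcal N\le1$, Gronwall's lemma gives $\mathcal N\le C_nT\lambda^{(C+1)T-n}$. Taking first $n$ and then $\lambda$ large proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{main} (i)}

\textbf{Step 1} (choice of $\delta$ and $\lambda$). Fix an integer $T\ge1/\eps$. By (\ref{high}), $u^E$ is bounded in $H^5$ on $[0,\tau_\eps]$, uniformly on $\mathcal K$. By (\ref{m3}), its defect in the equation with operator $M^\flat$ is at most $C\delta$. Lemma \ref{defect} and Proposition \ref{aver} give, for small $\delta$ and then large $\lambda$,
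\begin{equation}
\|v-u^E\|_{H^3}\le C\delta,\qquad\int\|Q_{\Psi^y}v-v\|^2\,d\nu(y)\le C\delta^2\qquad\text{on }[0,\tau_\eps]. \label{cons}
\end{equation}
The second bound follows from the first, (\ref{mu}) and (\ref{Qy}). Here $C$ does not depend on $\delta$. Fix $\delta$ small in terms of $\eps$ and $C$, and then fix $\lambda$.

\textbf{Step 2} (oscillation in time). Let $\nu_n$ be finitely supported probabilities converging weakly to $\nu$. Choose a smooth path $\Psi_t^n$, with period $1/n$ and equal to $\id$ near $t=0$, as follows. For each $y$ it rests at $\Psi^y$ for the fraction $(1-\frac1n)\nu_n(\{y\})$ of a period. In the remaining time it travels between $\id$ and the maps $\Psi^y$, by multiplying the amplitudes of the $36$ shears by a common factor in $[0,1]$. All these maps have displacement at most $C\delta\le\eps$. Their space derivatives are bounded independently of $n$, and so are the operators $M_{\Psi^n_t}$ on each $H^j$.

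The maps $y\mapsto Q_{\Psi^y}$ and $y\mapsto M_{\Psi^y}$ are strongly continuous on each $H^j$. The solutions $v$ with data in $\mathcal K$ form a compact subset of $C([0,T];H^5)$. Freezing $v$ on each period, we see that
\[
\int_0^tP\big(\curl v\times(M_{\Psi_s^n}-M)v\big)\,ds\longrightarrow0\quad\text{in }H^4,
\]
uniformly in $t\le T$ and on $\mathcal K$. By Lemma \ref{defect}, the solutions $v^n$ of (\ref{lag}) with operators $M_{\Psi^n_t}$ exist on $[0,T]$ for large $n$, and $v^n\to v$ uniformly in $H^3$. In the same way, uniformly on $\mathcal K$,
\[
\int_0^{\tau_\eps}\|Q_{\Psi^n_t}v^n-v\|^2dt\longrightarrow\int_0^{\tau_\eps}\!\!\int\|Q_{\Psi^y}v-v\|^2d\nu\,dt .
\]
Fix $n$ large, and let $\xi_0$ be the velocity field of $\Phi_t=(\Psi^n_t)^{-1}$. By (\ref{cons}), all the assertions hold on $[0,T]$.

\textbf{Step 3} (iteration). We have $\Phi_t=\id$ near $t=T$, and the states $u(T)$ form a compact subset of $H^\infty_\sigma$. Repeat the construction for this set on $[T,2T]$, and so on. \rule{0.5em}{0.5em}

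\section{The stochastic case: white noise of small variance}

From now on we work on $\T^3$. The fluctuation of Section 2 undoes each shear it has made. A Gaussian noise with independent increments cannot do this, so a different mechanism is needed.

We shall show that a small helical noise can change the sign of any prescribed set of Fourier modes of $u$. Changing all the signs would reverse time. Changing the signs of the high modes often enough stops the transfer of energy to them. The noise leaves behind an oscillating error whose velocity is small but whose vorticity is very large. This error consists of thin layers, and we prove first that it does not shorten the life of an analytic solution.

\subsection{Preliminaries on analytic fields}

For $s=3,4$ the spaces $H^s_\rho(\T^4)$ are algebras, with constants independent of $\rho$. Also $\|f\|_{4,\rho'}\le C(\rho-\rho')^{-1}\|f\|_{3,\rho}$ for $\rho'<\rho\le1$. We say that $f_n\to f$ \emph{analytically} if $f_n\to f$ in $H^4_\rho$ for some $\rho>0$. Equivalently, the holomorphic extensions converge uniformly on some complex strip. Products, derivatives, $P$, and composition and inversion of diffeomorphisms preserve this convergence, by Cauchy's estimates and the holomorphic inverse function theorem.

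We use two known results. The first is that a solution of the unperturbed Euler equations which is smooth on $[0,T]$ and has an analytic datum lies in $C([0,T];H^4_\rho)$ for some $\rho>0$, see \cite{BB}, \cite{KV}. The second is the abstract Cauchy--Kovalevskaya theorem \cite{Nis}. After rescaling the time and the unknown, it gives the following statement.

\begin{theorem}
\label{CK}For $\rho_0\in(0,1]$ there is $c>0$ with the following property. Suppose that, for every $\rho\in(0,\rho_0]$, $F$ is continuous from $[0,T]\times\{\|f\|_{4,\rho}\le r\}$ to $H^3_\rho$ and Lipschitz in $f$ with constant $\ell$, and that $F(t,0)=0$. If $\ell T\le c$ and $\|f_0\|_{4,\rho_0}\le r/2$, then $\dot f=F(t,f)$, $f(0)=f_0$, has a solution on $[0,T]$ with $\|f(t)\|_{4,\rho_0/2}\le r$.
\end{theorem}

We describe oscillating fields by profiles $f(y,\theta)$ on $\T^4$, evaluated at $\theta=\kappa\cdot y$ with $\kappa\in\Z^3$. The gradient becomes $\nabla^\kappa=\nabla_y+\kappa\partial_\theta$. Let $\Pi$ project the Fourier coefficient at $(k,j)\in\Z^3\times\Z$ orthogonally on the span of $k+j\kappa$. The range of $\Pi$ consists of $\nabla^\kappa$-gradients, and $\Pi f=0$ means $\nabla^\kappa\cdot f=0$. For a matrix field $A(y)$ put
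\[
R_A=(\Pi AA^T\Pi+1-\Pi)^{-1}\Pi .
\]
When the inverse exists, $R_Af$ is a $\nabla^\kappa$-gradient and $\Pi AA^TR_A=\Pi$.

\begin{lemma}
\label{press}Let $A_0$ range over a compact subset of $H^4_{\rho_1}$ consisting of pointwise invertible matrix fields. There are $\rho_0,r_0,C>0$ such that the following holds for all $\kappa$ and all $\rho\le\rho_0$. The operator $R_{A_0}$ has norm at most $C$ on $H^3_\rho$ and on $H^4_\rho$. The map $A\mapsto R_A$, from the ball $\|A-A_0\|_{3,\rho}\le r_0$ to the operators on $H^3_\rho$, is bounded by $C$ together with its first two derivatives.
\end{lemma}

\begin{proof}
Let $G=A_0A_0^T$ and $\mathcal M=\Pi G\Pi+1-\Pi$. This operator is coercive on $L^2$, uniformly in $\kappa$, and $[\partial,\mathcal M]=\Pi(\partial G)\Pi$. Hence $\mathcal M^{-1}$ is uniformly bounded on $H^s$ for $s=0,\dots,4$. By Young's inequality,
\[
\|e^{\rho|D|}\mathcal Me^{-\rho|D|}-\mathcal M\|_{H^s\to H^s}\le C\sum_k\la k\ra^4(e^{\rho|k|}-1)|\hat G(k)|,
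\]
and this tends to zero with $\rho$. Both assertions follow by Neumann series.
\end{proof}

\subsection{Stability under layered oscillations}\label{seclayer}

\begin{definition}
Let $u_n,u\in L^2_\sigma$ be analytic. We write $u_n\leadsto u$ if there are vectors $\kappa_n\in\Z^3$, diffeomorphisms $Y_n\to Y$, and profiles $v_n\to Y^*u$ on $\T^4$, both converging analytically, such that
\[
Y_n^*u_n\equiv v_n(y,\kappa_n\cdot y).
\]
\end{definition}

Nothing is assumed about $\kappa_n$, so the vorticities may diverge arbitrarily fast. It is enough that $v_n$ converge to a field $v(y)\equiv Y^*u$, since a fixed curl-free field can be added to $v_n$. Analytic convergence implies $\leadsto$.

Write $\Phi\cdot u=Q_{\Phi^{-1}}u$ for the velocity with vorticity $\Phi_*\curl u$. Replacing $Y_n$ by $\Phi_n\circ Y_n$ shows that
\begin{equation}
u_n\leadsto u,\quad\Phi_n\to\Phi\text{ analytically}\qquad\Longrightarrow\qquad\Phi_n\cdot u_n\leadsto\Phi\cdot u. \label{push}
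\end{equation}

\begin{proposition}
\label{layer}Let $u_n,u$ solve the unperturbed Euler equations, with $u_n(0)\leadsto u(0)$, and let $u$ be smooth on $[0,T]$. Then $u_n$ is smooth on $[0,T]$ for large $n$, $u_n\to u$ in $C([0,T];L^2)$, and $u_n(T)\leadsto u(T)$. If the data converge analytically, so does $u_n(T)$.
\end{proposition}

\begin{proof}
\textbf{Step 1} (the profile equations). Let $\dot X=u(t,X)$, $X(0)=Y$. We look for a solution $u+w$ with
\begin{equation}
w(t,Z(t,y))=U(t,y,\kappa\cdot y),\qquad\dot Z=u(t,Z)+\bar U,\qquad Z=X+\eta. \label{ansatz}
\end{equation}
Let $A=\adj DZ$ be the adjugate matrix. It equals $(DZ)^{-1}$ when $Z$ preserves volume. In that case the Euler equations for $u+w$ follow from
\begin{equation}
\dot U+(A\tilde U\cdot\nabla^\kappa)U+Du(t,Z)U+A^T\nabla^\kappa q=0,\qquad\nabla^\kappa\cdot(AU)=0. \label{prof}
\end{equation}
By Piola's identity, $\dv_y(AU)=\tr(A\,D_yU)$. So the constraint is equivalent to
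\[
\tr(A\,D_y\bar U)=0,\qquad\kappa\cdot A\tilde U=-\tr(A\,D_y\partial_\theta^{-1}\tilde U).
\]
The second identity removes $\kappa$ from the nonlinear term. Under the constraint, the second and third terms in (\ref{prof}) add up to
\[
\mathcal T=(A\tilde U\cdot\nabla_y)U-\tr(A\,D_y\partial_\theta^{-1}\tilde U)\,\partial_\theta U+Du(t,Z)U.
\]
Let $A'$ be the derivative of $\adj$ at $DZ$ in the direction $D_y(u(t,Z)+\bar U)$. We shall solve
\begin{equation}
\dot\eta=u(t,X+\eta)-u(t,X)+\bar U,\qquad\dot U=-\mathcal T-A^TR_A(A'U-A\mathcal T). \label{sys}
\end{equation}

For a solution of (\ref{sys}) we have $A'=\dot A$. Since $\Pi AA^TR_A=\Pi$, it follows that $\frac d{dt}\Pi(AU)=0$. So the constraint holds for all $t$ if it holds initially. Then
\[
\frac d{dt}\det DZ=(\det DZ)(\dv u)(t,Z)+\tr(A\,D_y\bar U)=0.
\]
Thus, if $\det DZ(0)=1$, each $Z(t)$ is a volume-preserving covering of degree one, hence a diffeomorphism. Therefore (\ref{prof}) holds, and (\ref{ansatz}) defines a solution of the Euler equations.

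\textbf{Step 2} (small solutions exist on $[0,T]$). Since $u$ is analytic uniformly in time, so is $X$. A sufficiently thin complex strip is mapped by every $X(t)$ into half of the strip where $u$ is holomorphic. By Cauchy's estimates,
\[
\|(\partial^\alpha u)(t,X)\|_{4,\rho_0}\le C^{|\alpha|+1}\alpha!
\]
for small $\rho_0$. So $u(t,X+\eta)$ and $Du(t,X+\eta)$ are power series in $\eta$, convergent in a ball of $H^4_\rho$ whose radius does not depend on $\rho\le\rho_0$.

Let $F(t,\eta,U)$ be the right-hand side of (\ref{sys}). No factor in it carries more than one derivative of $(\eta,U)$. We decrease $\rho_0$ so that Lemma \ref{press} applies to $A_0=(DX)^{-1}$. Then $F$ maps a fixed ball of $H^4_\rho$ to $H^3_\rho$, continuously in $t$. Its first two derivatives are bounded uniformly in $t$, $\kappa$ and $\rho\le\rho_0$.

We have $F(t,0)=0$, and the second component of $F$ vanishes whenever $U=0$. Hence the differential of $F$ at zero is
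\[
L(t)(\eta,U)=\Big(Du(X)\eta+\bar U,\ -Du(X)U-A_0^TR_{A_0}\big(\dot A_0-A_0Du(X)\big)U\Big).
\]
This operator loses no derivative. It is uniformly bounded on $H^3_\rho$ and on $H^4_\rho$, and so are its propagator $\mathcal U(t)$ and $\mathcal U(t)^{-1}$ for $t\le T$. The unknown $f=\mathcal U^{-1}(\eta,U)$ solves
\[
\dot f=\mathcal U^{-1}(F-L)(\mathcal Uf).
\]
On the ball of radius $r$, this right-hand side has Lipschitz constant at most $Cr$ from $H^4_\rho$ to $H^3_\rho$. By Theorem \ref{CK}, all sufficiently small data give solutions on $[0,T]$, with
\begin{equation}
\sup_{t\le T}\|(\eta,U)(t)\|_{4,\rho_0/2}\le C\|(\eta,U)(0)\|_{4,\rho_0}. \label{small}
\end{equation}
The threshold and the constant do not depend on $\kappa$, and $\rho_0$ can be any sufficiently small number.

\textbf{Step 3} (conclusion). Take $\kappa=\kappa_n$, $\eta_n(0)=Y_n-Y$ and $A_n=(DY_n)^{-1}$. The profiles $f_n=A_n^Tv_n-u(0)\circ Y_n$ tend to zero analytically. Through (\ref{ansatz}) they describe fields $\equiv u_n(0)-u(0)$. Put
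\[
U_n(0)=f_n-A_n^TR_{A_n}A_nf_n-c_n,
\]
where the constant $c_n$ gives $U_n(0,y,\kappa_n\cdot y)$ mean zero. This profile satisfies the constraint and tends to zero analytically. We have only subtracted a gradient and a constant, so it describes exactly $u_n(0)-u(0)$.

Steps 1 and 2 and uniqueness now show that $u_n$ is smooth on $[0,T]$ for large $n$, and that $u_n\to u$ uniformly. At time $T$, by (\ref{small}), we have $Z_n\to X$ and $(DZ_n)^T(u\circ Z_n+U_n)\to X^*u$ analytically. The latter are profiles of $Z_n^*u_n$, so $u_n(T)\leadsto u(T)$. If the data converge analytically, we can take $\kappa_n=0$. Then $u_n(T)-u(T)=U_n(T,\cdot,0)\circ Z_n(T)^{-1}$ tends to zero analytically.
\end{proof}

\subsection{The operators produced by a small noise}

In this subsection the noise acts instantaneously. A \emph{random shear} is a map
\begin{equation}
S(x)=x+\mathrm{Re}\,(G\,b\,e^{ik\cdot x}),\qquad k\in\Z^3\setminus\{0\},\quad b\in\mathbb C^3,\quad b\cdot k=0, \label{shear}
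\end{equation}
where the real and imaginary parts of $G$ are independent standard Gaussians. Its \emph{cost} is $|b|^2|k|^{2\beta}$. A \emph{kick} is a finite composition of independent random shears, and its cost is the sum of their costs.

Fix a closed ball $\mathcal Z$ of $H^4_\rho\cap L^2_\sigma$. It is compact in $L^2$, and $L^2$ convergence within it is analytic convergence. A \emph{family} is a map $h$ from $\mathcal Z$ to analytic fields in $L^2_\sigma$ such that $z_n\to z$ implies $h(z_n)\to h(z)$ analytically. One should think of $h(z)$ as the current state of the solution with datum $z$.

Each family is bounded in some $H^4_{\rho'}$. Otherwise we could choose $z_n$ with $\|h(z_n)\|_{4,1/n}>n$, and a convergent subsequence would give a contradiction. We write $h_n\leadsto h$ if $h_{n_j}(z_j)\leadsto h(z)$ whenever $n_j\to\infty$ and $z_j\to z$.

\begin{definition}
A function $\varphi$ from families to $[0,1]$ is \emph{admissible} if $h_n\leadsto h$ implies $\liminf\varphi(h_n)\ge\varphi(h)$. A Fourier multiplier $\Theta$ of polynomial growth is \emph{realizable} if, for every admissible $\varphi$, every family $h$ and every $\eta>0$, there is a kick $\Phi$ of cost less than $\eta$ with
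\[
\mathbf E\,\varphi(\Phi\cdot h)>\varphi(\Theta h)-\eta .
\]
\end{definition}

In the application, $\varphi(h)$ is the probability that the rest of the evolution succeeds when started from $h$.

\begin{lemma}
\label{closure}i) If $\varphi$ is admissible and $\Phi$ is a kick, then $h\mapsto\mathbf E\,\varphi(\Phi\cdot h)$ is admissible.

ii) A product of realizable operators is realizable.

iii) If for each family $h$ there are realizable $\Theta_n$ with $\Theta_nh\leadsto\Theta h$, then $\Theta$ is realizable.
\end{lemma}

\begin{proof}
By (\ref{push}), $\varphi(\Phi\cdot h)$ is lower semicontinuous in the Gaussian variables, hence measurable. Now (i) follows from (\ref{push}) and Fatou's lemma. To realize $\Theta_2\Theta_1$, first choose a kick $\Phi_2$ for $\Theta_2$, the function $\varphi$ and the family $\Theta_1h$. Then choose an independent kick $\Phi_1$ for $\Theta_1$, the admissible function $g\mapsto\mathbf E\,\varphi(\Phi_2\cdot g)$ and the family $h$. If both choices are made with $\eta/2$, then $\Phi_2\circ\Phi_1$ is the required kick. For (iii), note that $\varphi(\Theta_nh)>\varphi(\Theta h)-\eta/2$ for large $n$.
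\end{proof}

For $e\in\Z^3\setminus\{0\}$ and a real even function $p(k)$ of polynomial growth, set
\[
E_e(p)u=u+P\big(p(D)(e\cdot\curl u)\,e\big).
\]
On $\hat\omega(k)$ this operator acts as $1+p(k)N_e$, where $N_e=i(k\times e)e^T$. Since $N_e^2=0$, we have $E_e(p)E_e(q)=E_e(p+q)$. Constant $p$ corresponds to the $\alpha$-effect.

\begin{lemma}
\label{alpha}For every $\alpha\in\R$, the operator $E_e(\alpha)$ is realizable.
\end{lemma}

\begin{proof}
\textbf{Step 1} (a helical shear). Let $\zeta(\theta)$ be a trigonometric polynomial with mean zero and values in $e^\perp$. Define $\alpha_\zeta$ by $\frac12\overline{\zeta\times\zeta'}=\alpha_\zeta e$. For integer $\lambda$ let $a=\lambda^{-1/2}$ and $S_\lambda(x)=x+a\zeta(\lambda e\cdot x)$. We claim that
\begin{equation}
S_\lambda\cdot h\leadsto E_e(\alpha_\zeta)h\qquad\text{as }\lambda\to\infty. \label{alphalim}
\end{equation}
Put $g(x,\theta)=a\zeta'(\theta)\cdot u(x-a\zeta(\theta))$. At $\theta=\lambda e\cdot x$ we have
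\[
(S_\lambda^{-1})^*u=u(x-a\zeta)-\lambda ge\equiv u(x-a\zeta)+\nabla_x\partial_\theta^{-1}\tilde g-\lambda\bar ge .
\]
The first two terms on the right equal $u+O(a)$. The matrix $\overline{\zeta_j\zeta_i'}$ is antisymmetric and $\lambda a^2=1$, so Taylor's formula gives
\[
-\lambda\bar g=\sum_{i,j}\overline{\zeta_j\zeta_i'}\,\partial_ju_i+O(a)=\alpha_\zeta\,e\cdot\curl u+O(a).
\]
The errors are $O(a)$ on a fixed complex strip around $\T^4$, uniformly for $u$ in a bounded subset of $H^4_{\rho'}$. This proves (\ref{alphalim}), with $Y_\lambda=\id$ and $\kappa_\lambda=\lambda e$.

\textbf{Step 2} (law of large numbers). We may assume $\alpha\neq0$. Choose orthonormal $a_1,a_2\perp e$ with $a_1\times a_2=\mathrm{sgn}(\alpha)e/|e|$, and take
\[
\zeta(\theta)=\sum_{j=1}^n\Big(\frac{|\alpha||e|}{jn}\Big)^{1/2}\mathrm{Re}\,\big(G_j(a_1-ia_2)e^{ij\theta}\big).
\]
Then $\alpha_\zeta=\frac\alpha{2n}\sum_j|G_j|^2$, which tends to $\alpha$ almost surely. Shears along the planes orthogonal to $e$ compose by adding their displacements. So $S_\lambda$ is a kick, and its cost is $C_n\lambda^{2\beta-1}$. By (\ref{alphalim}) and Fatou's lemma, used twice,
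\[
\liminf_{n\to\infty}\ \liminf_{\lambda\to\infty}\ \mathbf E\,\varphi(S_\lambda\cdot h)\ge\liminf_{n\to\infty}\mathbf E\,\varphi(E_e(\alpha_\zeta)h)\ge\varphi(E_e(\alpha)h).
\]
Since $\beta<\frac12$, it suffices to take first $n$ and then $\lambda$ large.
\end{proof}

A \emph{sign change} is a scalar multiplier whose symbol is even and takes the values $\pm1$.

\begin{proposition}
\label{sign}Every sign change is realizable.
\end{proposition}

\begin{proof}
Throughout, $e,f,n,n'$ are nonzero integer vectors.

\textbf{Step 1} (polynomial symbols). Let $\mathcal P_e$ be the set of real even polynomials $p$ such that $E_e(tp)$ is realizable for all $t\in\R$. By Lemmas \ref{closure} and \ref{alpha}, it is a vector space containing the constants. With $d=k\cdot(e\times f)$, a direct computation gives $N_eN_fN_e=d^2N_e$. Therefore, as $r\to\infty$,
\[
E_e(r)E_f(r^{-2}p)E_e(-r)=1+r^{-2}p\,(1+rN_e)N_f(1-rN_e)\longrightarrow E_e(-d^2p).
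\]
These symbols are polynomials of bounded degree whose coefficients converge. By Lemma \ref{closure}, $d^2\mathcal P_f\subset\mathcal P_e$.

We claim that $(k\cdot n)^2q\in\mathcal P_e$ whenever $n\perp e$ and $q$ is a homogeneous polynomial of even degree. For degree zero, take $f=n\times e$, so that $e\times f=|e|^2n$. Suppose that the claim holds for some degree, for all pairs $e,n$, and let $q$ have that degree. Given $n\perp e$ and $n'$ with $n'\cdot e\ne0$, take $f=n\times n'$. Then $n'\perp f$, so $(k\cdot n')^2q\in\mathcal P_f$. Also $e\times f=(e\cdot n')n$, so $(k\cdot n)^2(k\cdot n')^2q\in\mathcal P_e$. These squares $(k\cdot n')^2$ span all quadratic forms, and the claim follows for the next degree.

\textbf{Step 2} (general symbols). For every $\sigma>0$, polynomials are dense in $\ell^2(\Z^3,e^{-2\sigma|k|})$. Indeed, if $c$ is orthogonal to them, then $\sum_kc_ke^{-2\sigma|k|}e^{ik\cdot x}$ is analytic and all its derivatives vanish at $0$, so $c=0$.

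Let $p$ be real, even and of polynomial growth, and suppose that it vanishes on $\{k\cdot n=0\}$ for some $n\perp e$. Write $p=(k\cdot n)^2q$, with $q=0$ on this plane. Given a family $h$ bounded in $H^4_{\rho'}$, take $\sigma=\rho'/4$ and even polynomials $q_j\to q$ in the space above. Then $E_e((k\cdot n)^2q_j)h\to E_e(p)h$ in $H^4_{\rho'/2}$, uniformly on $\mathcal Z$. So $E_e(p)$ is realizable.

\textbf{Step 3} (a half turn). Let $e,f$ be two different coordinate vectors, and let $\Sigma=-\Sigma$ be a subset of $\{d\ne0\}$. Put $p=1_\Sigma$ and $q=-2d^{-2}1_\Sigma$. By Step 2, $\Theta=E_e(p)E_f(q)$ is realizable. It is the identity outside $\Sigma$. For $k\in\Sigma$, in the basis $k\times e$, $k\times f$ of $k^\perp$, its matrix is
\[
\begin{pmatrix}1&-idp\\0&1\end{pmatrix}\begin{pmatrix}1&0\\idq&1\end{pmatrix}.
\]
The determinant is $1$ and the trace is $2+d^2pq=0$, so the square of this matrix is $-1$. Thus $\Theta^2$ changes the sign exactly on $\Sigma$. Every symmetric subset of $\Z^3\setminus\{0\}$ is a disjoint union of three sets of this kind.
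\end{proof}

\subsection{From sign changes to absence of blow-up}

Let $B(f,g)=P(\curl f\times g)$. For a sign change $J$, set $B^J(f,g)=JB(Jf,Jg)$. Let $P_N$ be the projection on $|k|\le N$, and set $B_N(f,g)=P_NB(P_Nf,P_Ng)$. All these maps satisfy (\ref{kato}) with the same constant.

\begin{lemma}
\label{colour}$B_N$ is the arithmetic mean of finitely many maps $B^J$.
\end{lemma}

\begin{proof}
Call $k$ high if $|k|>N$. Join two pairs $\pm k$ and $\pm l$ of high frequencies if $0<|k-l|\le N$ or $0<|k+l|\le N$. This graph has bounded degree and no loops, so it has a proper colouring with finitely many colours. Give each colour an independent uniform sign, and give the low frequencies the sign $+1$.

In $B^J$, the interaction of nonzero frequencies $k=l+l'$ is multiplied by the product of their three signs. If none of them is high, the product is $1$. If one or three are high, its mean is zero by parity. If exactly two are high, they have different colours, and the mean is again zero.
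\end{proof}

Let $V(t,z)$ solve $\partial_tV+B_N(V,V)=0$ with $V(0)=z$. Its high modes are constant, and its low modes solve the Galerkin system. So $V$ is global and $\|V(t,z)\|=\|z\|$. Let $\mathcal B_m=\{u\in L^2_\sigma:\|u\|_{4,1/m}\le m\}$.

\begin{proposition}
\label{block}Let $T\ge1$ and $\eta>0$, and let $N$ be so large that $\|z-P_Nz\|\le\eta/8$ on $\mathcal Z$. There are $m$, a time $T'\ge T$, a closed set $I\subset[0,T')$ with $|I|\le\eta$, and smooth fields $\xi_1,\xi_2$ supported in the interior of $I$, with space-homogeneous covariance and $\sum_j\int\|\xi_j\|_{C^\beta}^2dt\le\eta$, such that the following holds with probability at least $1-\eta$. For every $z\in\mathcal Z$, the solution of (\ref{euler}) with datum $z$ is smooth on $[0,T']$, and
\[
u(T')\in\mathcal B_m,\qquad\|u(t)-V(t,z)\|\le\eta\quad\text{for }t\in[0,T']\setminus I.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1} (exact sign changes). Divide $[0,T]$ into $n$ intervals of length $\tau$. On the $j$-th interval, $0\le j<n$, let $J(t)=J_j$, where the $J_j$ run periodically through the list of Lemma \ref{colour}. The paths $V$ are bounded in $C^1([0,T];H^5)$, uniformly on $\mathcal Z$. So their defect in the equation $\partial_tv+B^{J(t)}(v,v)=0$ is $O(\tau)$. By Lemma \ref{defect}, for small $\tau$ the solutions $v$ of this equation exist on $[0,T]$, and $\|v-V\|\le\eta/8$. Hence
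\[
\|J(t)v-V\|\le\|v-V\|+2\|z-P_Nz\|<\eta/2 .
\]
The field $J(t)v$ solves the unperturbed Euler equations on each interval. At time $j\tau$ it undergoes the sign change $\Theta_j=J_jJ_{j-1}$, where $J_{-1}=1$. Let $\mathcal E$ be the Euler flow for time $\tau$, and put $h_0(z)=z$ and $h_{j+1}=\mathcal E\Theta_jh_j$. These are families, by Proposition \ref{layer}.

\textbf{Step 2} (kicks). Call a family $h$ \emph{$j$-good} if, for every $z$, the Euler solution $u$ from $h(z)$ is smooth on $[0,\tau]$ and satisfies $\|u(t)-V(j\tau+t,z)\|<\eta/2$ there. If $h$ is $j$-good and $h^l\leadsto h$, then $h^l$ is $j$-good for large $l$. Otherwise a convergent subsequence of offending points $z_l$ would contradict Proposition \ref{layer}. The same proposition gives $\mathcal Eh^l\leadsto\mathcal Eh$.

We choose the kicks backwards in time, starting from $\varphi_n=1$. Given an admissible $\varphi_{j+1}$, define $\psi_j(h)=\varphi_{j+1}(\mathcal Eh)$ if $h$ is $j$-good, and $\psi_j(h)=0$ otherwise. We have just seen that $\psi_j$ is admissible. By Step 1, $\psi_j(\Theta_jh_j)=\varphi_{j+1}(h_{j+1})$. By Proposition \ref{sign} there is a kick $\Phi_j$, of cost as small as we like, such that the admissible function $\varphi_j(h)=\mathbf E\,\psi_j(\Phi_j\cdot h)$ satisfies
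\[
\varphi_j(h_j)>\varphi_{j+1}(h_{j+1})-\frac\eta{2n}.
\]
Take the kicks independent, and apply $\Phi_0,\mathcal E,\Phi_1,\mathcal E,\dots$ in this order to $h_0$. Let $\mathcal O$ be the set of values of the Gaussian variables for which the family obtained after $\Phi_j$ is $j$-good for every $j$. It is open, by (\ref{push}) and the preceding paragraph. By Fubini's theorem its probability is $\varphi_0(h_0)>1-\eta/2$.

\textbf{Step 3} (white noise). Fix $\chi\in C_c^\infty(0,1)$ with $\int\chi^2=1$. For each of the finitely many random shears (\ref{shear}) in these kicks, in their order, insert an additional time interval $[t_0,t_0+\delta]$. On it set
\[
\xi_1+i\xi_2=\delta^{-1/2}\chi\big((t-t_0)/\delta\big)\,b\,e^{ik\cdot x}.
\]
Let $I$ be the union of these intervals and $T'=T+|I|$. At each time the covariance is a multiple of $\mathrm{Re}(b\otimes\bar b\,e^{ik\cdot(x-y)})$, so it is homogeneous. The quantity $\sum_j\int\|\xi_j\|^2_{C^\beta}dt$ is at most a constant times the total cost, so we can make it less than $\eta$.

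Since $b\cdot k=0$, the flow of the noise from $t_0$ to $t_0+s\delta$ is
\[
S_s(x)=x+\mathrm{Re}(G_sbe^{ik\cdot x}),\qquad G_s=\int_0^s\chi\,d(\hat W^1-i\hat W^2),
\]
where $\hat W_s=\delta^{-1/2}(W_{t_0+s\delta}-W_{t_0})$. The paths $G$ of different intervals are independent, and their joint law does not depend on $\delta$. Each $G_1$ has the law required in (\ref{shear}). We may therefore hold these paths fixed while $\delta\to0$.

On one inserted interval, write $u=S_s\cdot v$. Equation (\ref{lag}) becomes
\[
\partial_sv=-\delta P(\curl v\times M_sv),\qquad M_sv=A\big(A^Tv-A^TR_AAA^Tv-c\big),\qquad s\in[0,1].
\]
Here $A=(DS_s)^{-1}$, $\kappa=0$, and the constant $c$ gives the bracket mean zero. By Lemma \ref{press}, $M_s$ is bounded on $H^3_{\rho'}$, uniformly for small $\rho'$. So Theorem \ref{CK} applies with $\ell=O(\delta)$ on any fixed ball. It follows that, if $\delta\to0$ and the states at the beginning of the interval converge analytically to $u_*$, then the solutions exist across the interval, and the states at its end converge analytically to $S_1\cdot u_*$.

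\textbf{Step 4} (passage to the limit). Take $\delta=1/m$, and let $\vartheta(t)=|[0,t]\setminus I|$. Fix paths whose endpoints lie in $\mathcal O$. We claim that, for all large $m$ and all $z\in\mathcal Z$, the solution is smooth on $[0,T']$, ends in $\mathcal B_m$, and satisfies $\|u(t)-V(\vartheta(t),z)\|<\eta/2$ outside $I$.

If not, the claim fails along a subsequence, at points $z_m\to z$. Apply Step 3 on each inserted interval, and Proposition \ref{layer} on each of the others. We find that, for large $m$, the solutions exist and converge outside $I$ to the kicked evolution of $z$ from Step 2. Their final states converge analytically, so they eventually lie in $\mathcal B_m$. This is a contradiction.

By Fatou's lemma, the properties in the claim hold with probability at least $1-\eta$ when $m$ is large. Finally $|t-\vartheta(t)|\le|I|=O(1/m)$, and $V$ is Lipschitz in time with values in $L^2$, uniformly on $\mathcal Z$. This proves the proposition.
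\end{proof}

\medskip

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Apply Proposition \ref{block} successively, with $T=1/\eps$ and $\eta=2^{-l-1}\eps$ for $l=1,2,\dots$. For $l=1$, let $\mathcal Z$ be a ball containing $\mathcal K$. At each later stage, let $\mathcal Z$ be the ball $\mathcal B_m$ produced by the previous one. Place the resulting noises one after another in time. Each stage lasts at least one unit of time, so the fields are smooth on $[0,\infty)\times\T^3$.

The variances, the measures of the sets $I$, and the probabilities of failure each add up to at most $\eps$. Since $V$ conserves the $L^2$ norm, so do the errors in $\|u(t)\|$. If no stage fails, all solutions with data in $\mathcal K$ are global.

It remains to compare $u$ with $u^E$. By (\ref{high}), $u^E$ is bounded in $H^6$ on $[0,\tau_\eps]$, uniformly on $\mathcal K$. So its defect in the equation for $V$ is $O(1/N)$. By Lemma \ref{defect}, $\|V-u^E\|\le\eps/2$ on $[0,\tau_\eps]$, provided that $N$ is chosen large at the first stage.
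\end{proof}

\end{document}
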